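\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution for the dispersion generalized BO equation]{Soliton resolution for the dispersion generalized Benjamin--Ono equation near the integrable exponent}
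\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long time behavior of all finite energy solutions of $\partial_tu-\partial_xD^\alpha u+\partial_x(u^2)=0$ for $\alpha$ in an interval $(1,\alpha_0)$, where no integrable structure is known. Each solution splits into decoupled solitons and a remainder which tends to zero uniformly on the line, and in the energy norm to the right of every ray $x=\delta t$, $\delta>0$. No smallness or spatial decay is assumed, and the convergence holds along all times. In particular, the energy decays in every region $|x|=o(t)$ and there are no breathers. The proof rests on virial estimates which hold for large solutions in every moving frame.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the initial value problem (IVP) for the dispersion generalized Benjamin--Ono equation
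\begin{equation}\label{eq}
\begin{cases}
\partial_tu-\partial_xD^\alpha u+\partial_x(u^2)=0,\qquad x,t\in\R,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $\widehat{D^sf}(\xi)=|\xi|^s\widehat f(\xi)$. The exponents $\alpha=1$ and $\alpha=2$ give the Benjamin--Ono (BO) and Korteweg--de Vries (KdV) equations, which are completely integrable. The intermediate exponents arise in a model of coastal vorticity waves \cite{SV}. For them no integrable structure is known, and besides $\int u\,dx$ one has only the conserved mass and energy
\[
M(u)=\int u^2\,dx,\qquad E(u)=\int h(u)\,dx,\qquad h(u)=uD^\alpha u-\tfrac23u^3.
\]

For $1<\alpha<2$ the IVP is globally well-posed in $L^2(\R)$ \cite{HIKK} and in the energy space $H^{\alpha/2}(\R)$ \cite{MV}. By a \emph{solution} we mean one with $u_0\in H^{\alpha/2}(\R)$. It is bounded in $H^{\alpha/2}\subset L^\infty$, and on bounded time intervals it is a limit in $C_tH^{\alpha/2}$ of $H^\infty$ solutions \cite{MV}.

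The solitons of \eqref{eq} are the waves $\cQ_c(x-ct)$, $c>0$, where
\[
\cQ_c(x)=c\,Q(c^{1/\alpha}x),\qquad D^\alpha Q+Q=Q^2 .
\]
Here $Q$ is the ground state. It is even, positive and decreasing in $|x|$, and up to symmetries it is the only optimizer of $\|f\|_3^3\le C\|D^{\alpha/2}f\|_2^{1/\alpha}\|f\|_2^{3-1/\alpha}$ \cite{FL}. Hence the translates of $\cQ_c$ are the only minimizers of $E$ with mass $M(\cQ_c)=c^{2-1/\alpha}M(Q)$. For $\alpha=1$ the ground state is $U(x)=2/(1+x^2)$.

The soliton resolution conjecture asserts that solitons are the only coherent structures which survive as $t\to\infty$. Our main result proves this for an open interval of fractional exponents.

\begin{theorem}\label{T:res}
There is $\alpha_0>1$ with the following property. Let $1<\alpha<\alpha_0$ and let $u$ be any solution of \eqref{eq}. Then there are an empty, finite or infinite sequence of speeds $c_1\ge c_2\ge\dots>0$ with $\sum_jM(\cQ_{c_j})\le M(u_0)$, and functions $x_j(t)$ with
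\[
x_j(t)/t\to c_j,\qquad x_j(t)-x_{j+1}(t)\to+\infty\qquad(t\to\infty),
\]
such that, for every $\delta>0$ different from the $c_j$, the function
\[
u_\delta(x,t)=u(x,t)-\sum_{c_j>\delta}\cQ_{c_j}(x-x_j(t))
\]
satisfies
\begin{gather}
\lim_{t\to\infty}\int_{x>\delta t}\big(u_\delta^2+|D^{\alpha/2}u_\delta|^2\big)(x,t)\,dx=0,\label{res1}\\
\limsup_{t\to\infty}\|u_\delta(t)\|_{L^\infty(\R)}\le Q(0)\,\delta.\label{res2}
\end{gather}
\end{theorem}

The number $\alpha_0$ does not depend on the solution. Letting $\delta=\delta(t)$ decrease slowly to $0$, one obtains a single remainder which tends to zero in $L^p(\R)$ for all $2<p\le\infty$. Negative times are covered by the symmetry $u(x,t)\mapsto u(-x,-t)$.

The second result describes the region behind the solitons.

\begin{theorem}\label{T:decay}
Let $1<\alpha<\alpha_0$ and let $u$ be any solution. If $0\le b(t)=o(t)$, then
\begin{equation}\label{dec1}
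\lim_{t\to\infty}\Big(\sup_{x\le b(t)}|u(x,t)|+\int_{|x|\le b(t)}|D^{\alpha/2}u(x,t)|^2\,dx\Big)=0 .
\end{equation}
Moreover, for every $B>0$,
\begin{equation}\label{dec2}
\int_1^\infty\!\!\int_{-Bt}^0\Big(\Big|D^\alpha u+\frac{x}{(1+\alpha)t}\,u\Big|^2+u^4\Big)\,dx\,\frac{dt}t<\infty .
\end{equation}
\end{theorem}

Estimate \eqref{dec2} says that the remainder is radiation: at the point $x<0$ it oscillates, on average, at the frequency whose linear group velocity is $x/t$.

\begin{corollary}\label{C:liou}
Let $1<\alpha<\alpha_0$. If $\{u(\cdot+y(t),t):t\ge0\}$ is precompact in $H^{\alpha/2}$ for some function $y$, then $u$ is zero or a soliton. In particular, there are no breathers of any size or speed.
\end{corollary}

\begin{remark}
For the BO equation, Freire, Linares, Mu\~noz and Ponce \cite{FLMP} used virial estimates to prove decay of large solutions in $|x|<t^b$, $b<2/3$, along a sequence of times. They also proved decay in the exterior regions $x\ge C_0t$ and $x\le-t\log^{1+\eta}t$, and left the soliton and dispersive regions open. Their work is our starting point. Sequential decay under an $L^1$ hypothesis had been obtained in \cite{MP} and, for \eqref{eq}, in \cite{LMP}.

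For $\alpha=1$ much more has since been derived from G\'erard's explicit formula. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for regular decaying data. Badreddine, Killip and Vi\c san \cite{BKV} identified the limits along rays for all $L^2$ data; see also \cite{GG,PT}. No such formula is available for $1<\alpha<2$.

Methods independent of integrability have given asymptotic stability near solitons \cite{MM,KM} and special multi-soliton solutions \cite{Ey,LW}. They have also given large data scattering for defocusing equations, which have no solitons \cite{KK,CLS}. We know of no earlier description of arbitrary solutions of \eqref{eq} for a fractional $\alpha$.
\end{remark}

\begin{remark}
The constant $\alpha_0$ comes from compactness arguments and is not explicit, and we do not reach the whole range $1<\alpha<2$. We do not claim that the remainder approaches a solution of the linear equation, nor that its $L^2$ norm vanishes in every region $|x|=o(t)$.
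\end{remark}

We deduce these results from two virial estimates. For $c\in\R$ put
\[
e_c(u)=h(u)-\lambda(c)u^2,\qquad
\lambda(c)=\begin{cases}-c/(1+\alpha),&c\le0,\\-\kappa c,&c\ge0,\end{cases}
\qquad\kappa=\frac{2\alpha-1}{3\alpha-1}.
\]
The number $\lambda(c)$ is the energy per unit mass of a linear wave, or of a soliton, which travels with speed $c$. We show that, for every solution, the density $e_c$ flows to the left across any line of speed $c$. We begin with lines which move to the left.

\begin{theorem}\label{T:left}
Let $1<\alpha<\alpha_0$. There are $a>0$, $R_*\ge1$ and a smooth function $\psi$ with
\begin{equation}\label{psi}
\psi\sim\jp x^{-2},\qquad|\psi^{(n)}|\le C_n\psi,\qquad\textstyle\int\psi=1,
\end{equation}
such that the following holds with $\Psi(x)=\int_{-\infty}^x\psi$. Let $u$ be a solution, $c\le0$, $y\in\R$, and let $R:[t_1,t_2]\to[R_*,\infty)$ be Lipschitz. Then, with $z=(x-y-ct)/R(t)$,
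\begin{multline}\label{left}
\Big[\int\Psi(z)e_c(u)\,dx\Big]_{t_1}^{t_2}
+a\int_{t_1}^{t_2}\!\!\int\psi(z)\big(|(D^\alpha-\lambda(c))u|^2+u^4\big)\frac{dx\,dt}{R}\\
\le C\int_{t_1}^{t_2}\Big(\frac1{R^3}+\frac{R'^2}R\Big)dt .
\end{multline}
The constant $C$ depends only on $\alpha$ and on upper bounds for $\|u_0\|_{H^{\alpha/2}}$ and $|c|$.
\end{theorem}

For lines which move to the right, scaling reduces matters to $c=1$. Given a constant $R\ge1$, let
\begin{equation}\label{phi}
\phi(x)=\jp{x/R}^{-9/8},\qquad\Phi(x)=\int_{-\infty}^x\phi,\qquad\|f\|_\phi^2=\int\phi|f|^2 .
\end{equation}
A finite, possibly empty, set $X=\{x_1<\dots<x_N\}$ is called $L$-separated if $x_{j+1}-x_j\ge L$ for all $j$. We put
\[
S_X=\sum_jQ(\cdot-x_j),\qquad V(X)=\sum_{j<N}\frac{\min(\phi(x_j),\phi(x_{j+1}))}{(x_{j+1}-x_j)^{9/4}},
\]
and we let $\mathfrak d(f)$ be the infimum of $\|f-S_X\|_\phi^2+V(X)$ over all $1$-separated sets $X$.

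\begin{theorem}\label{T:right}
Let $1<\alpha<\alpha_0$. There are $a>0$, $R\ge1$ and a functional $\mathcal G$ on $L^2(\phi\,dx)$, Lipschitz on bounded sets and with $|\mathcal G(f)|\le\|f\|_\phi^2$, such that $\cL(f)=\int\Phi\,e_1(f)\,dx+\mathcal G(f)$ satisfies
\begin{equation}\label{right}
\Big[\cL\big(u(\cdot+t,t)\big)\Big]_{t_1}^{t_2}+a\int_{t_1}^{t_2}\mathfrak d\big(u(\cdot+t,t)\big)\,dt\le0
\end{equation}
for every solution $u$ and all $t_1<t_2$.
\end{theorem}

\begin{remark}
Weighted estimates of this type go back to Kato \cite{Ka}. Near solitons, monotonicity of localized mass and energy is due to Martel and Merle \cite{MM} and Martel \cite{Ma}. Nonlocal versions appear in \cite{KM,KMR}, and \cite{KMR} also argues by perturbation in $\alpha$, from $\alpha=2$. The comparison of the mass and energy fluxes for large defocusing solutions is due to Tao \cite{Tao}. Time dependent scales are used as in \cite{MP,FLMP}, and \eqref{dec2} is modelled on Graf's propagation estimate \cite{Gr}.

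The mechanism here is the following. For $\alpha=1$ the total flux of $e_c$ equals $4\|(L_u-\lambda(c))\Pi u\|_2^2$, where $\Pi$ projects on positive frequencies and $L_uf=Df-\Pi(uf)$ is the Lax operator. This square degenerates in two places, and there a perturbation could destroy its sign. On small wave packets we find that the term of first order in $\alpha-1$ is positive, with coefficient $4\log2-1$. On soliton trains, of any length, the functional $\mathcal G$ removes a linear term, and the algebraic tails of the solitons repel each other. We use nothing about the dynamics of the BO equation.
\end{remark}

Section \ref{S:pre} lists the identities and estimates that we need. In Section \ref{S:res} we derive Theorems \ref{T:res} and \ref{T:decay} and Corollary \ref{C:liou} from Theorems \ref{T:left} and \ref{T:right}. These are proved in Sections \ref{S:left} and \ref{S:right}. Appendix \ref{S:app} supplies the proofs omitted in Section \ref{S:pre}.

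\section{Preliminaries}\label{S:pre}

From now on $1\le\alpha\le5/4$ and $\epsilon=\alpha-1$. We write $(f,g)=\int fg$, and for a weight $\omega$ we set $\|f\|_\omega^2=\int\omega|f|^2$ and $\|f\|_{\alpha,\omega}^2=\|f\|_\omega^2+\|D^\alpha f\|_\omega^2$. Unless we say otherwise, implicit constants are independent of $\alpha$ and $R$.

For a smooth function $\Omega$, bounded together with its derivatives, let $\omega=\Omega'$ and
\[
\cR_\Omega=\partial_x[D^\alpha,\Omega]-\alpha\,\omega D^\alpha .
\]
This expression vanishes for $\Omega(x)=x$. We also put $p(u)=(1+\alpha)uD^\alpha u-\frac43u^3$.

\begin{lemma}\label{L:vir}
Consider an $H^\infty$ solution in the frame of speed $c$, so that $\partial_tu=\partial_xr$ with $r=D^\alpha u+cu-u^2$. With $\lambda=\lambda(c)$,
\begin{align}
-\frac d{dt}\int\Omega u^2&=\int\omega\,(p(u)+cu^2)+(u,\cR_\Omega u),\label{vir0}\\
-\frac d{dt}\int\Omega e_c(u)&=\int\omega r^2+\big(r,\partial_x([D^\alpha,\Omega]u-2(c+\lambda)\Omega u)\big)\label{vir1}\\
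&=\int\omega f_c(u)+(D^\alpha u-\lambda u-u^2,\cR_\Omega u),\label{vir2}
\end{align}
where $f_c(u)=r^2+\alpha rD^\alpha u-(c+\lambda)(p(u)+cu^2)$. If $c=-(1+\alpha)\lambda$ and $g=(D^\alpha-\lambda)u$, then
\begin{equation}\label{fc}
\begin{gathered}
f_c(u)=(1+\alpha)g^2-(2+\alpha)u^2g+u^4-\tfrac\alpha3\lambda u^3,\\
e_c(u)=u\big(g-\tfrac23u^2\big),\qquad p(u)+cu^2=u\big((1+\alpha)g-\tfrac43u^2\big).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Since $[\partial_xD^\alpha,\Omega]=(1+\alpha)\omega D^\alpha+\cR_\Omega$, we have
\begin{equation}\label{ibp}
2\big(D^\alpha f,(\Omega f)'\big)=(1+\alpha)\int\omega fD^\alpha f+(f,\cR_\Omega f).
\end{equation}
The left side of \eqref{vir0} is $2(r,(\Omega u)')$, so \eqref{vir0} follows. The gradient of $\int\Omega e_c(u)$ is $2\Omega r+[D^\alpha,\Omega]u-2(c+\lambda)\Omega u$, which gives \eqref{vir1}. The rest is substitution.
\end{proof}

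The next four lemmas are proved in the appendix.

\begin{lemma}\label{L:com}
{\rm(a)} One has $\|[D^{\alpha/2},\Omega]f\|_2\lesssim\|\Omega\|_\infty^{1-\alpha/2}\|\omega\|_\infty^{\alpha/2}\|f\|_2$ and
\[
\|[D^\alpha,\Omega]f\|_2\lesssim\|\jp\xi\widehat\omega\|_1\|f\|_{H^{1/2}},\qquad
\|\cR_\Omega f\|_2\lesssim\|\jp\xi\widehat{\omega'}\|_1\|f\|_{H^{1/2}} .
\]
{\rm(b)} For $\phi$ as in \eqref{phi}, $\|f'\|_\phi\lesssim\|f\|_{\alpha,\phi}$ and $\|\cR_\Phi f\|_{1/\phi}\lesssim R^{-1/8}\|f\|_{\alpha,\phi}$.

\noindent{\rm(c)} If $\alpha>1$, $\psi$ satisfies \eqref{psi} and $\omega=\psi(\cdot/R)$, $R\ge1$, then
\[
\|\cR_\Omega f\|_{1/\omega}\le C_{\alpha,\psi}R^{-1}\big(\|f\|_{\alpha,\omega}+\|f\|_2\big).
\]
\end{lemma}

\begin{lemma}\label{L:Q}
One has $|Q^{(n)}(x)|\le C_n\jp x^{-2-n}$, and $Q\to U$ uniformly, with all derivatives, as $\alpha\to1$. Moreover,
\begin{equation}\label{poh}
\int e_c(\cQ_c)=0,\qquad\int\big(p(\cQ_c)+c\cQ_c^2\big)=0 .
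\end{equation}
The even function $W=Q*Q^2$ is nonincreasing on $(0,\infty)$, and $-W'(x)\gtrsim x^{-13/4}$ for $x\ge L_0$, where $L_0$ is an absolute constant.
\end{lemma}

Let $\Lambda$ be the multiplier with symbol $\sgn(\xi)|\xi|^\alpha$, and let
\[
\Delta(f,g)=\Lambda(fg)-f\Lambda g-g\Lambda f .
\]
For $\alpha=1$ we have $\Lambda=-i\partial_x$ and $\Delta=0$. For $\alpha>1$ put $\nabla_yf=f(\cdot+y)-f$ and $\gamma_\alpha=\int_0^\infty(y-\sin y)y^{-1-\alpha}dy\sim1/\epsilon$. Testing on exponentials gives
\begin{equation}\label{Lam}
\Lambda f=\frac i{2\gamma_\alpha}\int\frac{\sgn y}{|y|^{1+\alpha}}(\nabla_yf-yf')\,dy,\qquad
\Delta(f,g)=\frac i{2\gamma_\alpha}\int\frac{\sgn y}{|y|^{1+\alpha}}\nabla_yf\,\nabla_yg\,dy .
\end{equation}
Hence
\begin{equation}\label{Del}
|\Delta(f,g)|\lesssim\epsilon\,\cS f\,\cS g,\qquad\text{where }(\cS f)^2=\int|\nabla_yf|^2|y|^{-1-\alpha}dy .
\end{equation}
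Let $\mathsf M$ be the Hardy--Littlewood maximal operator and $\cM f=(\mathsf M|f|^{3/2})^{2/3}$. The operator $\cM$ is bounded on $L^p$ for $p>3/2$.

\begin{lemma}\label{L:sq}
For $f\in H^\infty$ one has $(\cS f)^2\lesssim\cM f\cdot\cM(D^\alpha f)$ pointwise.
\end{lemma}

The last lemma concerns the weight \eqref{phi}. Put
\[
k(x)=\jp x^{-7/4},\qquad\phi_*(y,\ell)=\phi(|y|+\ell),\qquad\bar\phi(x,y)=\frac{\Phi(x)-\Phi(y)}{x-y}.
\]
Thus $\phi_*(y,\ell)$ is the minimum of $\phi$ on $[y-\ell,y+\ell]$. Given a set $X$, let $k_j=k(\cdot-x_j)$ and $d_j=\dist(x_j,X\setminus\{x_j\})\le\infty$. A prime on a sum means that the indices are distinct.

\begin{lemma}\label{L:sum}
One has $\phi(x)\lesssim\jp{x-y}^{9/8}\phi(y)$, $\ \phi*k\lesssim\phi$, and
\begin{equation}\label{W}
\int_{y-\ell}^{y+\ell}\phi\lesssim\ell\jp{\ell/R}^{1/8}\phi_*(y,\ell),\qquad
|\bar\phi(x,y)-\phi(x)|\lesssim\Big|\frac{x-y}R\Big|^{1/8}\phi(x).
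\end{equation}
If $X$ is $1$-separated, each of the following quantities is $\lesssim V(X)$:
\[
\sum_j\phi(x_j)\Big(\sum_{i\ne j}k_i(x_j)\Big)^2,\quad
\Big\|{\sum}'k_ik_j\Big\|_\phi^2,\quad
\int\phi{\sum}'k_ik_jk_l,\quad
\Big\|\sum_jk_j\mathbf 1_{|x-x_j|\ge d_j/4}\Big\|_\phi^2 .
\]
\end{lemma}

By the Cauchy--Schwarz inequality, $\phi*k\lesssim\phi$ implies that convolution with $k$ is bounded on $L^2(\phi\,dx)$. The same holds for its discrete versions on $1$-separated sets. We refer to this as Schur's test.

\section{Proof of Theorems \ref{T:res} and \ref{T:decay} and Corollary \ref{C:liou}}\label{S:res}

In this section we assume Theorems \ref{T:left} and \ref{T:right}. The exponent $\alpha$ and the solution $u$ are fixed, and constants may depend on them. By Lemma \ref{L:com}(a),
\begin{equation}\label{cut}
\Big|\int\Omega h(u)\Big|\lesssim\|\Omega\|_{W^{1,\infty}},\qquad
\int\Omega fD^\alpha f=\int\Omega|D^{\alpha/2}f|^2+o(1)\quad\text{as }\|\Omega'\|_\infty\to0,
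\end{equation}
for $\Omega$ bounded in $L^\infty$ and $f$ bounded in $H^{\alpha/2}$. We fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$.

For $c>0$ let $T_{c,y}f=c^{-1}f(y+c^{-1/\alpha}\cdot)$ and $\Phi_c=\Phi(c^{1/\alpha}\cdot)/\Phi(\infty)$, and define
\begin{equation}\label{Lc}
\cL_c(f,y)=\frac{c^{3-1/\alpha}}{\Phi(\infty)}\cL(T_{c,y}f)=\int\Phi_c(x-y)e_c(f)+O\Big(\int\Phi_c'(x-y)f^2\Big).
\end{equation}
By scaling and Theorem \ref{T:right}, $\cL_c(u(t),y+ct)$ is bounded and nonincreasing in $t$, and its decrease controls $\int\mathfrak d(T_{c,y+ct}u(t))\,dt$. All constants are locally uniform in $c>0$. Moreover, $\cL_c(u(t),y)$ is continuous in $c$, uniformly in $t$ and $y$. For the main term this follows from \eqref{cut}. For $\mathcal G$ it holds because $\phi\in L^1$ and the functions $u(t)$ are uniformly bounded and H\"older continuous.

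\begin{lemma}\label{L:coarse}
For every $c\in\R$ and $\eta>0$ there is $\ell>0$ such that
\[
\int\Theta(x-ct_2)e_c(u(t_2))\le\int\Theta(x-ct_1)e_c(u(t_1))+\eta
\]
whenever $t_1<t_2$ and $\Theta$ is a $C^1$ function with $0\le\Theta\le1$ and $0\le\Theta'\le1/\ell$.
\end{lemma}

\begin{proof}
By the conservation laws we may assume $\Theta(-\infty)=0$. If $c>0$, integrate $\cL_c(u(t),y+ct)$ against $\Theta'(y)\,dy$. This gives a nonincreasing function of the form $\int(\Theta*\Phi_c')(x-ct)e_c(u)+O(1/\ell)$. As $\ell\to\infty$ we have $\|\Theta*\Phi_c'-\Theta\|_{W^{1,\infty}}\to0$ uniformly in $\Theta$, and \eqref{cut} concludes.

If $c\le0$, use \eqref{left} with
\begin{equation}\label{Rt}
R(t)^2=R_0^2+\min(t-t_1,t_2-t).
\end{equation}
Its right side is then $O(1/R_0)$. Fix $R_0$ large and average in $y$ as before.
\end{proof}

The next lemma classifies all local limits. The idea is to join the points where the limit is taken by a broken line, along which the total dissipation is finite.

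\begin{lemma}\label{L:limits}
Suppose that $t_n\to\infty$ and $u(\cdot+y_n,t_n)\rightharpoonup u_\infty\ne0$ in $H^{\alpha/2}$. Then, along a subsequence, $y_n/t_n\to c\in(0,\infty)$, and $u_\infty$ is a translate of $\cQ_c$.
\end{lemma}

\begin{proof}
By \eqref{vir0} and Lemma \ref{L:com}(a), $|\frac d{dt}\int\theta(|x|/\ell)u^2|\lesssim1/\ell$ for $\ell\ge1$. Taking $\ell=|y_n|/4$, we see that $y_n/t_n$ is bounded. We pass to a subsequence such that $y_n/t_n\to c$, $\ t_{n+1}\ge2t_n$, and, if $c>0$, $\cL_c(u(t_n),y_n)$ converges. The slopes $s_n=(y_{n+1}-y_n)/(t_{n+1}-t_n)$ tend to $c$.

\emph{The case $c\le0$ cannot occur.} Let $R_0$ be large and $s\in[c-1,0]$. With $z=(x-y_n-s(t-t_n))/R_0$ put
\[
\mu(t)=\int\psi(z)u^2,\qquad\cD(t)=\int\psi(z)\big(|(D^\alpha-\lambda(s))u|^2+u^4\big).
\]
For large $n$ we have $\mu(t_n)\ge\mu_0>0$, with $\mu_0$ independent of $R_0$. Also $\mu^2\le R_0\cD$, and $|\mu'|\lesssim R_0^{-1}\cD^{1/2}+R_0^{-2}$ by \eqref{vir0}, \eqref{fc} and Lemma \ref{L:com}(a). It follows that
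\begin{equation}\label{gain}
\int_{t_n}^{t_n+R_0^{3/2}}\cD(t)\,dt\ge R_0^{1/4}.
\end{equation}
Indeed, otherwise $\mu$ would vary by $O(R_0^{-1/8})$ on this interval, and the integral would be at least $\mu_0^2R_0^{1/2}/4$.

Let $A_n=\int\Psi((x-y_n)/R_0)e_c(u(t_n))$, a bounded sequence. We claim that for large $n$
\begin{equation}\label{An}
A_{n+1}\le A_n-a'R_0^{-3/4}+CR_0^{-1},
\end{equation}
with $a'>0$ and $C$ independent of $R_0$. For large $R_0$ this is a contradiction.

If $s_n\le0$, apply \eqref{left} on the segment from $(y_n,t_n)$ to $(y_{n+1},t_{n+1})$, with $R$ as in \eqref{Rt}. Then \eqref{An} follows from \eqref{gain}, since replacing $e_{s_n}$ by $e_c$ costs $O(|s_n-c|)$.

If $s_n>0$ for a large $n$, then $c=0$, and we use three segments. Choose $R_1\ge2R_0$ so that Lemma \ref{L:coarse} applies to the translates of $\Psi(\cdot/R_1)$, with speed $1/R_0$ and $\eta=1/R_0$. First stay at $y_n$ and use \eqref{left} with $R^2=R_0^2+t-t_n$, until $R=R_1$. Next move with speed $1/R_0$, using Lemma \ref{L:coarse}, until $y_{n+1}$ is reached at a time $t_n'$. Since $s_n\to0$, we have $t_{n+1}-t_n'\to\infty$. Finally stay at $y_{n+1}$ and use \eqref{left} with $R^2=\min(R_1^2+t-t_n',R_0^2+t_{n+1}-t)$. The first segment gains \eqref{gain}, and each change of speed costs $O(1/R_0)$. This proves \eqref{An}.

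\emph{The case $c>0$.} By the uniform continuity in $c$, the decrease of $\cL_{s_n}$ along the segment from $(y_n,t_n)$ to $(y_{n+1},t_{n+1})$ tends to zero. Hence there are $\tau_n\to0$ such that $f_n=T_{s_n,y_n+s_n\tau_n}u(t_n+\tau_n)$ satisfies $\mathfrak d(f_n)\to0$. As $\partial_tu$ is bounded in $H^{-2}$, we have $f_n\rightharpoonup T_{c,0}u_\infty$. Choose $X_n$ with $\|f_n-S_{X_n}\|_\phi^2+V(X_n)\to0$. Every bounded interval eventually contains at most one point of $X_n$. So a subsequence of $S_{X_n}$ converges locally uniformly to $0$ or to a translate of $Q$. This limit is $T_{c,0}u_\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T:res}}
Let $t_n\to\infty$. We use the profile decomposition for bounded sequences in $H^s(\R)$, $s>1/2$; see \cite{Ge}. After extraction, there are at most countably many nonzero weak limits $g_j$ of $u(\cdot+y_j^n,t_n)$, with $|y_j^n-y_i^n|\to\infty$ for $i\ne j$ and $\sum M(g_j)\le M(u_0)$, such that
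\[
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{j\le J}g_j(\cdot-y_j^n)\Big\|_\infty=0 .
\]
By Lemma \ref{L:limits} we may assume that $g_j=\cQ_{c_j}$ and $y_j^n/t_n\to c_j$. For $\delta>0$ only finitely many $c_j$ exceed $\delta$. The function $u_\delta^n=u(t_n)-\sum_{c_j>\delta}\cQ_{c_j}(\cdot-y_j^n)$ therefore satisfies
\begin{equation}\label{sup}
\limsup_n\|u_\delta^n\|_\infty\le Q(0)\delta,\qquad\lim_n\|u_\delta^n\|_{L^\infty(x\ge\delta't_n)}=0\quad(\delta'>\delta).
\end{equation}
We must show that $u_\delta^n$ vanishes in the energy norm on the right, and that the speeds do not depend on $(t_n)$.

Let $\chi\in C_c^\infty(0,\infty)$ and put
\[
\mathsf n(t)=\int\chi^2\Big(\frac xt\Big)\Big(h(u)+\kappa\frac xtu^2\Big)dx,\qquad
\mathsf m(t)=\int\Big(\int_0^{x/t}\chi^2\Big)u^2\,dx .
\]
By monotonicity and dominated convergence, $\int(\chi^2)'(c)\,\cL_c(u(t),ct)\,dc$ has a limit $\ell_\infty$ as $t\to\infty$. By \eqref{Lc} and \eqref{cut}, this integral equals $\mathsf n(t)-\kappa\mathsf m(t)+o(1)$.

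Take $\delta$ to the left of the support of $\chi$ and let $z_n=\chi(x/t_n)u_\delta^n$. We expand $\mathsf n(t_n)$, and also $\mathsf m'(t_n)$ as given by \eqref{vir0}. The contributions of the solitons vanish in the limit by \eqref{poh}. The mixed terms vanish by weak convergence, and the cubic terms by \eqref{sup}. This leaves
\begin{align*}
\mathsf n(t_n)&=\|D^{\alpha/2}z_n\|_2^2+\kappa\int\frac x{t_n}z_n^2+o(1),\\
-t_n\mathsf m'(t_n)&=(1+\alpha)\|D^{\alpha/2}z_n\|_2^2+\int\frac x{t_n}z_n^2+o(1).
\end{align*}
As $(t_n)$ was arbitrary, $\mathsf n(t)\ge-o(1)$ and $t\mathsf m'(t)\le-\mathsf n(t)+o(1)$ as $t\to\infty$. So $\mathsf y=\kappa\mathsf m+\ell_\infty=\mathsf n+o(1)$ satisfies
\[
\mathsf y\ge-o(1),\qquad t\mathsf y'\le-\kappa\mathsf y+o(1),
\]
and therefore $\mathsf y\to0$. Thus $z_n\to0$ in $H^{\alpha/2}$, and $\mathsf m(t)$ converges.

Every function in $C_c^\infty(0,\infty)$ is a difference of two squares of such functions. Hence $\int\beta(x/t)u^2$ converges for every $\beta\in C_c^\infty(0,\infty)$. Along $(t_n)$ its limit is $\sum_j\beta(c_j)M(\cQ_{c_j})$. So the speeds and their multiplicities are independent of $(t_n)$.

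To treat large values of $x/t$, choose $c$ with $\kappa c\ge1+\sup_t\|u(t)\|_\infty$. Lemma \ref{L:coarse} on $[0,T]$ with $\Theta=\theta(\cdot/T)$, together with \eqref{cut}, gives
\[
\lim_{T\to\infty}\int_{x>(c+2)T}\big(u^2+|D^{\alpha/2}u|^2\big)(x,T)\,dx=0 .
\]

It remains to define $x_j(t)$. Let $c$ be a speed of multiplicity $N$, and let $J\subset(0,\infty)$ be a compact interval which has $c$ in its interior and contains no other speed. Choose $N$ points of $tJ$, in decreasing order, so that the sum of the corresponding translates of $\cQ_c$ is closest to $u(t)$ in $L^2(tJ)$. Along any sequence as above this distance tends to zero. So each of the $N$ centers $y_j^n$ of speed $c$ lies at bounded distance from one of the chosen points, hence from exactly one, and then at distance $o(1)$. Every sequence of times thus has a subsequence along which all the assertions of the theorem hold. \qed

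\subsection{Proof of Theorem \ref{T:decay}}
The uniform decay in \eqref{dec1} follows from \eqref{res2}. Fix $\delta>0$. By \eqref{res1} and \eqref{cut}, $\int\theta(x/(\delta t))h(u(t))$ converges as $t\to\infty$. Apply Lemma \ref{L:coarse} on $[T/2,T]$ with speed $-4\delta$, starting from the weight $\theta(2x/(\delta T))$. We obtain
\[
\limsup_{T\to\infty}\int\Big[\theta\Big(\frac{2x}{\delta T}+4\Big)-\theta\Big(\frac x{\delta T}\Big)\Big]h(u(T))\,dx\lesssim\delta .
\]
The bracket is nonnegative, equals $1$ for $|x|\le\delta T$, and vanishes for $|x|\ge2\delta T$. On its support $|u|\lesssim\delta+o(1)$ by \eqref{res2}. So \eqref{cut} gives $\limsup\int_{|x|\le\delta T}|D^{\alpha/2}u|^2\lesssim\delta$, which proves \eqref{dec1}.

For \eqref{dec2}, take $y=0$ and $R=R_*\sqrt t$, $t\ge1$, in \eqref{left}, and integrate over $c\in[-B-1,0]$. Given $x\in[-Bt,0]$, the speeds in this range with $|x-ct|\le\sqrt t$ fill a set of measure at least $t^{-1/2}$. For them $|\lambda(c)-\lambda(x/t)|\le t^{-1/2}$. Replacing $\lambda(c)$ by $\lambda(x/t)$ thus costs $O(\int_1^\infty t^{-2}dt)$, and \eqref{dec2} follows. \qed

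\subsection{Proof of Corollary \ref{C:liou}}
Let $u\ne0$. By Lemma \ref{L:limits}, a sequence $u(\cdot+y(t_n),t_n)$ converges strongly to a translate of some $\cQ_c$. Then $u_0$ has the mass and the energy of $\cQ_c$, so it is a translate of $\cQ_c$. \qed

\section{Proof of Theorem \ref{T:left}}\label{S:left}

For real $u\in H^\infty$ and $\lambda\in\R$ let $g=(D^\alpha-\lambda)u$ and
\[
\cF_\lambda(u)=\int\Big((1+\alpha)g^2-(2+\alpha)u^2g+u^4-\frac\alpha3\lambda u^3\Big).
\]
Write $u=q+\bar q$ with $q=\Pi u$, and put
\[
m=\lambda q+\Pi|q|^2,\qquad w=D^\alpha q-q^2-m,\qquad\widetilde w=\Pi\big(\bar qw-q\bar w+\Delta(q,\bar q)\big).
\]
Thus $w=(L_u-\lambda)\Pi u$ when $\alpha=1$. Taking real parts,
\begin{equation}\label{real}
2\re m=|q|^2+2\lambda\re q,\qquad2\re w=g-u^2+|q|^2 .
\end{equation}
We have $4\|w\|_2^2=2\|2\re w\|_2^2$ and $4(u^2-|q|^2)=3u^2+(q-\bar q)^2$. Since products of functions with positive frequencies have integral zero,
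\begin{gather*}
2\|u^2-|q|^2\|_2^2=\int u^4,\qquad\int u^3=6\re\int q^2\bar q,\\
\int g(q-\bar q)^2=2\re\int\Delta(q,q)\bar q+\frac\lambda3\int u^3 .
\end{gather*}
Combining these formulas gives
\begin{equation}\label{sos}
\cF_\lambda(u)=4\|w\|_2^2+\epsilon\big(\|g\|_2^2-(g,u^2)\big)+2\re\int\big(\Delta(q,q)-\epsilon\lambda q^2\big)\bar q .
\end{equation}

There is also an equation for $m$. By \eqref{real}, $\Lambda q=u(q+\lambda)-\bar m+w$. Applying $\Lambda$ to $m+\bar m=|q|^2+\lambda u$, and using $\Lambda\bar f=-\overline{\Lambda f}$, we find
\[
\Lambda(m+\bar m)=(q+\lambda)(m-\bar w)-(\bar q+\lambda)(\bar m-w)+\Delta(q,\bar q).
\]
After projecting on positive frequencies we arrive at the system
\begin{equation}\label{sys}
\Lambda q=q^2+m+w,\qquad\Lambda m=(q+\lambda)m+\lambda w+\widetilde w .
\end{equation}
Under the scaling $u\mapsto\mu^{-1}u(\mu^{-1/\alpha}\cdot)$, $\lambda\mapsto\lambda/\mu$, the amplitudes of $D^\alpha q$ and $w$ are divided by $\mu^2$, and that of $\widetilde w$ by $\mu^3$. When $\alpha=1$ and $w=0$, \eqref{sys} is an ordinary differential equation. This yields a rigidity statement which requires no bound on the mass.

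\begin{lemma}\label{L:rig}
Let $\alpha_n\to1$, $\lambda_n\to\lambda$ and $u_n\in H^\infty$. Suppose that, at $x=0$,
\[
\cM(u_n^2)+\cM(D^{\alpha_n}q_n)\le C,\qquad\cM w_n+\mathsf M\widetilde w_n\to0 .
\]
Then a subsequence of $q_n$ converges locally uniformly to a function $q$. Either $q=0$, or $\lambda<0$ and $q(x)=i/(x-y+i/(2|\lambda|))$ for some $y\in\R$.
\end{lemma}

\begin{proof}
By \eqref{real} and \eqref{sys}, $\cM(|q_n|^2)(0)$ and $\cM m_n(0)$ are bounded. Write $q_n=G*(q_n+D^{\alpha_n}q_n)$, where $G$ is the kernel of $(1+D^{\alpha_n})^{-1}$. These kernels are bounded in $H^{1/3}$, hence precompact in $L^3_{\rm loc}$, and they satisfy \eqref{G}. So the $q_n$ are locally bounded and equicontinuous. Along a subsequence, $q_n\to q$ locally uniformly and $m_n\rightharpoonup m$ in $L^{3/2}_{\rm loc}$. Both sequences converge as tempered distributions, so $\widehat q$ and $\widehat m$ are supported in $[0,\infty)$.

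For a test function $\varphi$ we have $\Lambda\varphi\to-i\varphi'$ uniformly, and $|\Lambda\varphi|\lesssim\jp x^{-2}$ by \eqref{Lam}. We may therefore pass to the limit in \eqref{sys} and \eqref{real}:
\begin{equation}\label{ode}
-iq'=q^2+m,\qquad-im'=(q+\lambda)m,\qquad2\re m=|q|^2+2\lambda\re q .
\end{equation}
Suppose that $m\not\equiv0$. Then $m$ never vanishes, and
\[
(-i\partial_x+\lambda)\frac qm=1,\qquad(-i\partial_x+\lambda)\frac1m=-\frac qm .
\]
If $\lambda=0$, then $1/m$ is a quadratic polynomial. So $m\in L^1$, and $\int m=0$ by the support of $\widehat m$. The last equation in \eqref{ode} gives $q=0$, and then $m=0$, a contradiction.

If $\lambda\ne0$, there are constants $b,b'$ with
\[
q/m=\lambda^{-1}+be^{-i\lambda x},\qquad1/m=-\lambda^{-2}+(b'-ibx)e^{-i\lambda x}.
\]
If $b=0$, then $m=\lambda q$ and again $q=0$. So $b\ne0$, and the functions
\[
m-\frac{ie^{i\lambda x}}{b(x+i)},\qquad q-\frac m\lambda-\frac i{x+i}
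\]
are integrable. Thus $\widehat m$ is continuous except for a nonzero jump at $\lambda$, which forces $\lambda>0$. Both functions now have nonnegative frequencies, so their integrals vanish. Hence $\int_{-T}^Tm\to0$ and $\int_{-T}^T\re q\to\pi$. The last equation in \eqref{ode} gives $\int|q|^2=-2\pi\lambda<0$, a contradiction. (This last identity is a case of Wu's relation \cite{Wu}.)

So $m=0$ and $q'=iq^2$. Then $q=0$ or $q=i/(x-y+i\eta)$, where $\eta>0$ by the support of $\widehat q$. In the second case \eqref{ode} gives $1+2\lambda\eta=0$.
\end{proof}

\begin{lemma}\label{L:pos}
There is $a>0$ such that, for all $\alpha>1$ close enough to $1$, all $\lambda\ge0$ and all real $u\in H^\infty$,
\[
\cF_\lambda(u)\ge a\epsilon\big(\|(D^\alpha-\lambda)u\|_2^2+\|u\|_4^4\big).
\]
\end{lemma}

\begin{proof}
By scaling and continuity we may take $\lambda=1$. Let $I=\|q\|_4^4\sim\|u\|_4^4$, so that $\|g\|_2\lesssim\|w\|_2+I^{1/2}$. If the lemma fails, there are sequences $\alpha\downarrow1$ and $u\ne0$ (we omit the index) with $\cF_1(u)\le o(\epsilon)(I+\|w\|_2^2)$. By \eqref{sos}, $\cF_1(u)=4\|w\|_2^2+\epsilon T$, where
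\[
T=\|g\|_2^2-(g,u^2)+2\re\cT(q,q,q),\qquad\cT(f_1,f_2,f_3)=\int\big(\epsilon^{-1}\Delta(f_1,f_2)-f_1f_2\big)\bar f_3 .
\]

\emph{Step 1: a first bound.} Fix a small $\delta>0$ and $\beta\in C_c^\infty(-2,2)$ with $\beta=1$ on $[-1,1]$. Let $q_1=\beta((D-1)/\delta)q$ and $q_2=q-q_1$. Then
\[
\|q_1\|_4+\|D^\alpha q_1\|_4\lesssim I^{1/4},\qquad\|q_2\|_{H^\alpha}\le C_\delta\|g\|_2 .
\]
With $\cS^*f=|f|+\cS f$, Lemma \ref{L:sq} gives
\begin{equation}\label{Sq}
\|\cS^*q_1\|_4\lesssim I^{1/4},\qquad\|\cS^*f\|_2\lesssim\|f\|_{H^\alpha},\qquad\|\cS^*f\|_{8/3}^2\lesssim\|f\|_4\|f\|_{H^\alpha}.
\end{equation}
By \eqref{Del}, $|\cT(f_1,f_2,f_3)|\lesssim\int\cS^*f_1\,\cS^*f_2\,|f_3|$. Expand $\cT(q,q,q)$ using $q=q_1+q_2$. The term without $q_2$ vanishes by the frequency supports. The terms with one factor $q_2$ are $O(I^{1/2}\|q_2\|_{H^\alpha})$, and the others are $O(I^{1/4}\|q_2\|_4\|q_2\|_{H^\alpha})$. Hence $|T|\le C_\delta(I+\|w\|_2^2)$, and so
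\begin{equation}\label{contra}
\|w\|_2^2=o(I),\qquad\|q_2\|_{H^\alpha}^2\le C_\delta I,\qquad\limsup T/I\le0 .
\end{equation}

\emph{Step 2: the amplitude is small.} Fix $\eta>0$ and $A>0$. There is $\eta'>0$ such that, far enough along the sequence, at every point where $|q|>\eta$ one has
\begin{equation}\label{alt}
\cM(u^2)+\cM(D^\alpha q)>A|q|^2\quad\text{or}\quad\cM w>\eta'|q|^2\quad\text{or}\quad\mathsf M\widetilde w>\eta'|q|^3 .
\end{equation}
Otherwise we could translate and rescale so that $|q(0)|=1$ and $0\le\lambda\le1/\eta$, in contradiction with Lemma \ref{L:rig}.

We integrate $|q|^4$ over the three parts of $\{|q|>\eta\}$ given by \eqref{alt}. On the first part we use $u^2,D^\alpha q_2\in L^2$ and $D^\alpha q_1\in L^4$, and get at most $C_{\delta,\eta}A^{-2}I$ for $A\ge1$. On the second we get $o(I)$. By \eqref{Del}, \eqref{Sq} and \eqref{contra}, $\widetilde w=\widetilde w_1+\widetilde w_2$ with $\|\widetilde w_1\|_2^2+\|\widetilde w_2\|_{4/3}^{4/3}=o(I)$. So the third part also gives $o(I)$. As $A$ is arbitrary, $\int_{|q|>\eta}|q|^4=o(I)$.

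The map $q\mapsto q_2$ is bounded on $L^\infty$ and on $L^4$. Hence $q_2$ is the sum of a function bounded by $C\eta$ and a function of $L^4$ norm $o(I^{1/4})$. It follows that $\|q_2\|_4^4\lesssim\eta^2\|q_2\|_2^2+o(I)$. As $\eta$ is arbitrary,
\begin{equation}\label{small}
\|q_2\|_4^4=o(I),\qquad\|q_1\|_4^4=(1+o(1))I .
\end{equation}

\emph{Step 3: the leading term.} By \eqref{contra} and \eqref{small}, $(D^\alpha-1)q=q_1^2+\Pi|q_1|^2+o(I^{1/2})$ in $L^2$. The frequencies of $q_1^2$ are within $4\delta$ of $2$, and those of $|q_1|^2$ are within $4\delta$ of $0$. Therefore
\[
\|q_2-q_1^2+\Pi|q_1|^2\|_{H^\alpha}\le(C\delta+o(1))I^{1/2}.
\]
Up to errors $o(I^{1/2})$ in $L^2$, we have $g=q_1^2+\bar q_1^2+|q_1|^2$ and $u^2=q_1^2+\bar q_1^2+2|q_1|^2$. So
\[
\|g\|_2^2-(g,u^2)=(3-4+o(1))I .
\]
By Step 1, \eqref{small} and the frequency supports,
\[
\cT(q,q,q)=\cT(q_1,q_1,q_1^2)-2\cT(q_1,\Pi|q_1|^2,q_1)+(O(\delta)+o(1))I .
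\]
If the frequencies of $f$ are within $4\delta$ of $\xi_0$, Bernstein's inequality gives
\[
\|\nabla_yf-(e^{i\xi_0y}-1)f\|_p\lesssim\min(1,\delta|y|)\|f\|_p .
\]
Inserting this in \eqref{Lam}, we obtain
\[
\|\Delta(q_1,q_1)-(2^\alpha-2)q_1^2\|_2\lesssim\epsilon\delta^{1/2}I^{1/2},\qquad
\|\Delta(q_1,\Pi|q_1|^2)\|_{4/3}\lesssim\epsilon\delta^{1/2}I^{3/4}.
\]
Now $(2^\alpha-2)/\epsilon\to2\log2$ and $\int|q_1|^2\Pi|q_1|^2=\frac12\|q_1\|_4^4$. Thus $\cT(q,q,q)/I=(2\log2-1)+1+O(\delta^{1/2})+o(1)$, and
\[
T/I=4\log2-1+O(\delta^{1/2})+o(1).
\]
For small $\delta$ this contradicts \eqref{contra}.
\end{proof}

\subsection{End of the proof}
Fix $\alpha$; constants may now depend on it. It suffices to treat $H^\infty$ solutions, since the dissipation in \eqref{left} is weakly lower semicontinuous.

Let $\eta>0$ be small, and let $0\le\chi\le1$ be smooth, supported in $[0,\eta]$ and equal to $1$ on $[\eta^2,\eta-\eta^2]$. We take $\psi=\varrho*\chi^3$, where $\varrho$ is the multiple of $\jp x^{-2}$ for which $\int\psi=1$. Then \eqref{psi} holds, and $\varrho*\chi^n=(1+O(\eta))\psi$ for $n=2,4$.

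We work in the moving frame, with $y=0$. Put $\chi_s=\chi(x/R-s)$ and $\cD=\int\psi(x/R)(g^2+u^4)$. By Lemma \ref{L:com}(a),
\[
\|(D^\alpha-\lambda)(\chi_su)-\chi_sg\|_2\le C_\eta R^{-1}\|u\|_{H^{1/2}} .
\]
Apply Lemma \ref{L:pos} to $\chi_su$ and integrate against $\varrho(s)\,ds$. By the choice of $\psi$, the term $\lambda u^3$, which is not controlled by $\cD$, receives exactly the weight $\psi(x/R)$. For a fixed $\eta\ll\epsilon$ we conclude from \eqref{fc} that
\[
\int\psi(x/R)f_c(u)\ge\tfrac12a\epsilon\,\cD-CR^{-2}.
\]
Now use \eqref{vir2} with $\Omega=\Psi(\cdot/R)$. By Lemma \ref{L:com}(c), the term containing $\cR_\Omega$ is at most $C_\alpha R^{-2}\cD+CR^{-2}\cD^{1/2}$. The variation of $R$ contributes at most
\[
\frac{|R'|}R\int\frac{|x|}R\psi\Big(\frac xR\Big)|u|\,\big|g-\tfrac23u^2\big|\le C\frac{|R'|}R\cD^{1/2},
\]
because $x^2\psi(x)$ is bounded. For $R\ge R_*(\alpha)$, Young's inequality gives \eqref{left}. \qed

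\section{Proof of Theorem \ref{T:right}}\label{S:right}

In this section $o(1)$ denotes a quantity which tends to zero as $(\alpha,R)\to(1,\infty)$. The convergence is uniform in the functions and the sets $X$ involved, but not in the other parameters. We write $Q_y=Q(\cdot-y)$, $Q_j=Q_{x_j}$, $S=S_X$, and $\nu=2(1-\kappa)$, so that $\nu=1$ for $\alpha=1$.

In the frame of speed $1$ the equation is $\partial_tu=\partial_xr$ with $r=D^\alpha u+u-u^2$. Let $\cE(u)=\int\Phi e_1(u)$. By \eqref{vir1}, $-\frac d{dt}\cE(u)$ equals
\[
\cJ(u)=\int\phi r^2+\big(r,\partial_x([D^\alpha,\Phi]u-\nu\Phi u)\big).
\]
Near a soliton this has a nonzero linear part. To remove it we introduce
\begin{equation}\label{J}
\zeta_y=[D^\alpha,\Phi]Q_y-\nu(\Phi-\Phi(y))Q_y,\qquad\cJ(u,X)=\cJ(u)-\sum_{y\in X}(r,\zeta_y').
\end{equation}
With $v=u-S_X$ we set
\[
\cD(u,X)=\|v\|_{\alpha,\phi}^2+\|v^2\|_\phi^2+V(X),\qquad\cD_0(u,X)=\|v\|_\phi^2+V(X).
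\]
We first show that $\cJ(u,X)\gtrsim\cD(u,X)$ for a suitable $X$. We then show that the subtracted term is, up to small errors, a time derivative.

A superscript $\flat$ indicates that $\Phi$ and $\phi$ are replaced by $x$ and $1$. In that case we assume $v\in C_c^\infty$. Then $\cJ^\flat(u)=\int f_1(u)$, and $(\zeta_0^\flat)'=\alpha D^\alpha Q-\nu(xQ)'$. Since $DU=(xU)'$, we have $\zeta_y^\flat=0$ for $\alpha=1$. By Lemma \ref{L:Q}, $|(\zeta_0^\flat)'|\le o(1)k$.

\subsection{Expansion and localization}
Let $\widetilde Q_j=(x-x_j)Q_j'$, $\ \widetilde S=\sum\widetilde Q_j$, and
\[
r_0=-{\sum}'Q_iQ_j,\qquad r_1={\sum}'\widetilde Q_iQ_j,\qquad r_2={\sum}'\big(\widetilde Q_i+\tfrac13Q_i\big)Q_jQ_l .
\]
Then $r=r_0+D^\alpha v+v-2Sv-v^2$, and $\|r\|_\phi^2\lesssim\cD(u,X)$ by Lemma \ref{L:sum}. Define
\begin{gather*}
\mathfrak f(X,v)=r^2+\alpha rD^\alpha v-\nu v\Big(\frac{1+\alpha}2D^\alpha v+\frac v2-Sv+\widetilde Sv-\frac23v^2+2r_1\Big)-\nu r_2,\\
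\cP(X)=\sum_{i<j}\big(\Phi(x_j)-\Phi(x_i)\big)\,|W'(x_j-x_i)| .
\end{gather*}
The term $\cP$ expresses the repulsion between the solitons. By Lemma \ref{L:Q}, $\cP(X)\gtrsim V(X)$ when $X$ is $L_0$-separated.

\begin{lemma}\label{L:exp}
If $X$ is $1$-separated, then $\cJ(u,X)=\nu\cP(X)+\int\phi\,\mathfrak f(X,v)+o(1)\cD(u,X)$. In the flat case there is no error term.
\end{lemma}

\begin{proof}
By \eqref{J},
\[
\cJ(u,X)=\int\phi r^2+\big(r,\partial_x[D^\alpha,\Phi]v\big)-\nu\Big(r,(\Phi v)'+\sum_j\Phi(x_j)Q_j'\Big).
\]
We use $(D^\alpha+1)Q_j'=2Q_jQ_j'$ and $r_0'=-2\sum Q_j'(S-Q_j)$, and integrate by parts. The last scalar product becomes
\begin{multline*}
\big(D^\alpha v,(\Phi v)'\big)+\int\phi\Big(\frac{v^2}2-Sv^2-\frac23v^3\Big)\\
+\sum_j\int(\Phi-\Phi(x_j))Q_j'\big(v^2+2(S-Q_j)v\big)+\sum_j\Phi(x_j)(Q_j',r_0).
\end{multline*}
Since $\int(Q_j^2)'Q_i=-W'(x_j-x_i)$, the last sum equals
\[
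-\cP(X)+{\sum}'\int\Big((\Phi-\Phi(x_j))Q_j'+\frac13\phi Q_j\Big)Q_iQ_l .
\]
By \eqref{W}, $(\Phi-\Phi(x_j))Q_j'=\phi\widetilde Q_j+O(R^{-1/8}\phi k_j)$, and Lemma \ref{L:sum} bounds the resulting errors by $o(1)\cD$. By \eqref{ibp}, the only other error is $(r-\frac\nu2v,\cR_\Phi v)$. It is $o(1)\cD$ by Lemma \ref{L:com}(b).
\end{proof}

Let $K\ge10$ and $I_s=[s,s+K)$. Let $0\le\chi\le1$ be supported in $I_0$ and equal to $1$ on $[1,K-1]$, with derivatives bounded independently of $K$. We assign each soliton as a whole to the windows which contain its center:
\[
X_s=X\cap I_s,\qquad v_s=\chi(\cdot-s)v,\qquad u_s=S_{X_s}+v_s .
\]
For a function $F$ of $s$ we write $\mathsf A[F]=K^{-1}\int\phi(s)F(s)\,ds$.

\begin{lemma}\label{L:loc}
Let $X$ be $1$-separated, and let $\cP_K$ be the part of $\cP$ with $x_j-x_i\ge K$. Up to errors bounded by $(CK^{-1/4}+o(1))\cD(u,X)$, with $C$ independent of $K$,
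\begin{gather*}
\cJ(u,X)=\mathsf A\big[\cJ^\flat(u_s,X_s)\big]+\nu\cP_K(X),\\
\|v\|_{\alpha,\phi}^2=\mathsf A\big[\|v_s\|_2^2+\|D^\alpha v_s\|_2^2\big],\qquad\|v^2\|_\phi^2=\mathsf A\big[\|v_s\|_4^4\big].
\end{gather*}
Moreover, $\mathsf A[\cD^\flat(u_s,X_s)]\lesssim\cD(u,X)$ if $R$ is large in terms of $K$.
\end{lemma}

\begin{proof}
The density $\mathfrak f+\nu r_2$ is a quadratic form in $v$, $v^2$, $D^\alpha v$, $Sv$, $\widetilde Sv$, $r_0$ and $r_1$. Let $F$ be one of these seven functions, and $F_s$ the same function built from $(X_s,v_s)$. We have $\|F\|_\phi^2\lesssim\cD$, and we claim that
\begin{equation}\label{atom}
\frac1K\iint\phi(x)|F_s-\mathbf 1_{I_s}F|^2\,dx\,ds\lesssim K^{-1/2}\cD .
\end{equation}
The set of $s$ for which $x$ is within distance $2$ of $\partial I_s$ has measure $O(1)$. This settles $v$ and $v^2$. The set of $s$ for which $I_s$ contains exactly one of two points $x,y$ has measure at most $2\min(K,|x-y|)$. So its indicator has norm $\lesssim(|x-y|/K)^{1/4}$, both in $L^2(ds/K)$ and in $L^1(ds/K)$. Since $|x-x_j|^{1/4}(Q_j+|\widetilde Q_j|)\lesssim k_j$, Minkowski's inequality and Lemma \ref{L:sum} give \eqref{atom} for $Sv$, $\widetilde Sv$, $r_0$ and $r_1$. They also give the corresponding $L^1$ bound $K^{-1/4}\cD$ for $r_2$.

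For $D^\alpha v$ we must also estimate $[D^\alpha,\chi(\cdot-s)]v$, for which we use \eqref{ker0}. The part $|z|\le1$ vanishes unless $x$ is within distance $2$ of $\partial I_s$, and it contributes $O(K^{-1}(\|v\|_\phi^2+\|v'\|_\phi^2))$. The part $|z|>1$ has $L^2(ds/K)$ norm $\lesssim K^{-1/4}k*|v|$. Lemma \ref{L:com}(b) and Schur's test complete the proof of \eqref{atom}. Hence
\[
\int\phi\,\mathfrak f(X,v)=\frac1K\iint\phi(x)\,\mathfrak f(X_s,v_s)\,dx\,ds+O(K^{-1/4})\cD,
\]
and the same holds for the densities $v^2+|D^\alpha v|^2$ and $v^4$.

Next we replace $\phi(x)$ by $\phi(s)$, using $|\phi(x)-\phi(s)|\lesssim R^{-1}\jp{x-s}^{9/8}\phi(s)$. At distance at least $1$ from $I_s$, the three localized densities are bounded by $C_K\jp{x-s}^{-4}\cD^\flat(u_s,X_s)$. So the replacement costs $C_KR^{-1}\mathsf A[\cD^\flat]$. Clearly $\mathsf A[V^\flat(X_s)]\lesssim V(X)$ for $R\ge K$. This gives first the bound on $\mathsf A[\cD^\flat]$, and then the two formulas for the norms.

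Finally, consider a pair with $x_j-x_i<K$. It appears in $\mathsf A[\cP^\flat(X_s)]$ with its weight in $\cP$ multiplied by $(1-(x_j-x_i)/K)(1+o(1))$. The missing part is nonnegative. By Lemma \ref{L:exp}, the first formula thus holds once $\cP_K$ is enlarged by these nonnegative missing parts; the errors $o(1)$ are admissible because the pairs in question contribute at most $C_KV(X)$. We include the missing parts in $\cP_K$ from now on, so that
\[
\cP_K(X)=\sum_{i<j}\min\Big(1,\frac{x_j-x_i}K\Big)\big(\Phi(x_j)-\Phi(x_i)\big)|W'(x_j-x_i)| .
\]
This is the meaning of $\cP_K$ in the statement. We use only that $\cP_K\ge0$, and that $\cP_K=\cP$ for $K$-separated sets.
\end{proof}

\subsection{Coercivity}
Fix a nonzero even function $\varpi_0\in C_c^\infty(-1,1)$ which is nonincreasing on $[0,1)$, and let $\varpi_{(y)}=\varpi_0'(\cdot-y)$. Then $(U',\varpi_{(0)})>0$, and $(U,\varpi_{(y)})$ has the sign of $y$.

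\begin{lemma}\label{L:hess}
There are $a,C>0$ such that, if $\alpha$ is close to $1$ and $X$ has at most one point,
\begin{align}
\cJ^\flat(u,X)&\ge a\|v\|_{H^\alpha}^2-C\sum_{y\in X}(v,\varpi_{(y)})^2-C\|v\|_4^4,\label{hess1}\\
\cJ^\flat(u,X)&\ge-o(1)\|v\|_{H^\alpha}^2-C\|v\|_{H^\alpha}^3.\label{hess2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{L:exp}, $\cJ^\flat(u,X)=\mathsf H_\alpha(v)+O(\|v\|_{H^\alpha}\|v\|_4^2)+\|v\|_4^4$, where $\mathsf H_\alpha$ is a quadratic form. Its constant coefficient part has the symbol
\[
(1+\alpha)|\xi|^{2\alpha}+(1+\kappa+\kappa\alpha)|\xi|^\alpha+\kappa\sim\jp\xi^{2\alpha}.
\]
This settles the case $X=\emptyset$. Let $X=\{0\}$. The other terms of $\mathsf H_\alpha$ are integrals of $v^2$ and $vD^\alpha v$ against decaying coefficients.

For $\alpha=1$ we have $\cJ^\flat(u,X)=\cF_{-1/2}(u)=4\|w\|_2^2$ by \eqref{fc} and \eqref{sos}. At $u=U$ we have $q=q_0=i/(x+i)$ and $m=w=0$. Let $\dot q,\dot m,\dot w$ be the variations of $q,m,w$ in the direction $v\in H^1$. Then $\mathsf H_1(v)=4\|\dot w\|_2^2\ge0$. If this vanishes, the linearization of \eqref{sys} and \eqref{real} reads
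\[
-i\dot q'=2q_0\dot q+\dot m,\qquad-i\dot m'=(q_0-\tfrac12)\dot m,\qquad\re\dot m=\re\big((\bar q_0-\tfrac12)\dot q\big).
\]
So $\dot m$ is a multiple of $e^{-ix/2}/(x+i)$. This function has negative frequencies, so $\dot m=0$. Then $\dot q=bq_0'$. Since $|q_0-\frac12|$ is constant, the third equation shows that $b$ is real. Thus $v=bU'$.

Now let $\alpha_n\to1$ and $\|v_n\|_{H^{\alpha_n}}=1$. Along a subsequence, $v_n\rightharpoonup v$ in $H^1$ and $D^{\alpha_n}v_n\rightharpoonup Dv$ in $L^2$. The terms with decaying coefficients converge. So $\liminf\mathsf H_{\alpha_n}(v_n)\ge\mathsf H_1(v)\ge0$, and the lower limit is positive if $v=0$. The first fact gives \eqref{hess2}. If $\mathsf H_1(v)=(v,\varpi_{(0)})=0$, then $v=0$. Hence $\mathsf H_\alpha(v)+(v,\varpi_{(0)})^2\gtrsim\|v\|_{H^\alpha}^2$ for $\alpha$ near $1$, and \eqref{hess1} follows.
\end{proof}

For $0<\sigma<1$ let $B_\sigma(u)$ be the set of points $x$ such that
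\[
\|u-f\|_{L^\infty(x-1/\sigma,\,x+1/\sigma)}>\sigma\quad\text{for $f=0$ and for every translate $f$ of $U$.}
\]
The next lemma controls this set. It is essential that $a_1$ does not depend on $K$.

\begin{lemma}\label{L:win}
Given $\sigma,\tau>0$, there is $a_1>0$ with the following property. For every $K$, if $\alpha$ is close enough to $1$ and $X$ is a $1$-separated subset of an interval of length $K$, then
\[
\cJ^\flat(u,X)\ge a_1\Big(\int_{B_\sigma(u)}(1+u^4)-\tau\cD^\flat(u,X)\Big).
\]
\end{lemma}

\begin{proof}
Write $\cD=\cD^\flat(u,X)$ and use the notation of Section \ref{S:left} with $\lambda=-1/2$. We have $\|u\|_{H^\alpha}^2+\|u\|_4^4\le C_K(1+\cD)$. By \eqref{Del} and Lemma \ref{L:sq}, $\|\Delta(q,q)\|_{4/3}^{4/3}$ and $\|\Delta(q,\bar q)\|_{4/3}^{4/3}$ are $o(1)(1+\cD)$. The coefficients of $\int f_1$ and $\cF_{-1/2}$ differ by $O(\epsilon)$. So \eqref{sos} and \eqref{J} give
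\begin{equation}\label{Jw}
\cJ^\flat(u,X)=4\|w\|_2^2+o(1)(1+\cD).
\end{equation}

Let $\mu=1+|u|$ and $A>0$. There is $\eta'=\eta'(A,\sigma)>0$ such that, for $\alpha$ near $1$, at each point of $B_\sigma(u)$ one has
\[
\cM(u^2)+\cM(D^\alpha q)>A\mu^2\quad\text{or}\quad\cM w>\eta'\mu^2\quad\text{or}\quad\mathsf M\widetilde w>\eta'\mu^3 .
\]
Otherwise we get a sequence of counterexamples, which we center at the origin. If $\mu(0)$ stays bounded, Lemma \ref{L:rig} shows that $u$ converges locally uniformly to $0$ or to a translate of $U$, contrary to $0\in B_\sigma(u)$. If $\mu(0)\to\infty$, we rescale so that $|u(0)|=1$. Then $\lambda\to0$, and Lemma \ref{L:rig} is again contradicted.

We integrate $\mu^4$ over the three sets. The functions $S$ and $D^\alpha\Pi S$ are bounded by an absolute constant, because $|D^\alpha Q|+|\Lambda Q|\lesssim\jp x^{-2}$. So for large $A$ the first alternative implies $\cM(v^2)+\cM(D^\alpha\Pi v)\gtrsim A\mu^2$, and the first set contributes $O(A^{-2}\cD)$. We fix $A$ so that this is at most $\tau\cD/4$. The second set contributes $C\|w\|_2^2$.

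By \eqref{real}, $|q|\le C+F$ with $\|F\|_4^4\lesssim\cD+\|w\|_2^2$. Hence $\widetilde w=\widetilde w_1+\widetilde w_2$, where
\[
\|\widetilde w_1\|_2\lesssim\|w\|_2,\qquad\|\widetilde w_2\|_{4/3}^{4/3}\lesssim\|w\|_2^{4/3}(\cD+\|w\|_2^2)^{1/3}+o(1)(1+\cD).
\]
The third set contributes $C(\|\widetilde w_1\|_2^2+\|\widetilde w_2\|_{4/3}^{4/3})$. By Young's inequality,
\[
\int_{B_\sigma(u)}\mu^4\le C(\sigma,\tau)\|w\|_2^2+\frac\tau2\cD+o(1)(1+\cD).
\]
Let $a_1=4/C(\sigma,\tau)$. In view of \eqref{Jw}, the lemma holds when $\cD\ge\delta_0$, for any fixed $\delta_0>0$.

Suppose that $\cD<\delta_0$, with $\delta_0$ small in terms of $K,\sigma,\tau$. Then $X$ has at most one point, since otherwise $V^\flat(X)\ge K^{-9/4}$. Also $\|v\|_\infty\lesssim\delta_0^{1/2}$, so $B_\sigma(u)=\emptyset$. The lemma now follows from \eqref{hess2}.
\end{proof}

\begin{lemma}\label{L:coer}
For every sufficiently large $L$ there is $a>0$ such that, for $\alpha$ close to $1$ and $R$ large, every real $u\in H^\infty$ admits an $L$-separated set $X$ with $\cJ(u,X)\ge a\cD(u,X)$.
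\end{lemma}

\begin{proof}
Let $X$ be a maximal $L$-separated subset of the bounded set
\[
\mathcal Z=\{y:\ u(y)\ge1,\ (u,\varpi_{(y)})=0\}.
\]

\emph{Short windows.} Apply Lemma \ref{L:loc} with $K=L$. Each window contains at most one point of $X$, and $\cP_K=\cP\gtrsim V$. For $x_j\in X$,
\[
|(v,\varpi_{(x_j)})|=|(S-Q_j,\varpi_{(x_j)})|\lesssim L^{-1/4}\sum_{i\ne j}k_i(x_j).
\]
If $x_j\in I_s$, then $(v_s,\varpi_{(x_j)})=(v,\varpi_{(x_j)})$ unless $x_j$ is within distance $2$ of $\partial I_s$. By Lemma \ref{L:sum}, $\mathsf A[\sum_{y\in X_s}(v_s,\varpi_{(y)})^2]\lesssim L^{-1/2}\cD$. For large $L$, \eqref{hess1} therefore gives $\cJ\ge2a_2\cD-C_2\int\phi v^4$, with absolute constants $a_2,C_2>0$. With $\eta^2=a_2/C_2$ this implies
\begin{equation}\label{short}
\cJ\ge a_2\cD-C_2\mathcal N,\qquad\mathcal N=\int_{|v|>\eta}\phi v^4 .
\end{equation}

\emph{Where $v$ is large.} We claim that $\{|v|>\eta\}\subset B_{2\sigma}(u)$ if $\sigma$ and $\epsilon$ are small. If not, there are $\alpha_n\to1$ and $u_n$ with $|v_n(0)|>\eta$, such that $u_n$ converges locally uniformly to $0$ or to some $U(\cdot-y)$. In the first case $X_n$ leaves every bounded interval, so $v_n(0)\to0$. In the second case every bounded sequence of points of $\mathcal Z_n$ tends to $y$, and such a sequence exists by the intermediate value theorem. By maximality and separation, exactly one point of $X_n$ tends to $y$, and the others go to infinity. Again $v_n(0)\to0$. The claim follows, and we fix $\sigma$.

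\emph{Long windows.} Now let $K$ be large in terms of $\sigma$. If $x$ lies in the middle half of $I_s$, then $|u-u_s|\lesssim1/K$ within distance $1/\sigma$ of $x$. If also $|v(x)|>\eta$, then $x\in B_\sigma(u_s)$ and $v(x)^4\lesssim1+u_s(x)^4$. Lemmas \ref{L:loc} and \ref{L:win} give
\begin{equation}\label{long}
\cJ\ge a_1\big(a_3\mathcal N-C_3\tau\cD\big)-\big(CK^{-1/4}+o(1)\big)\cD,
\end{equation}
with absolute constants $a_3,C_3>0$. Choose $\tau=a_2a_3/(4C_2C_3)$, which determines $a_1$. Then choose $K$, and finally $\alpha$ and $R$, so that the last term is at most $a_1C_3\tau\cD$. Adding $C_2/(a_1a_3)$ times \eqref{long} to \eqref{short} gives $(1+C_2/(a_1a_3))\cJ\ge a_2\cD/2$.
\end{proof}

\subsection{The corrector}

\begin{lemma}\label{L:zeta}
With $\ell=\jp{x-y}$ and $i,j\in\{0,1\}$,
\[
|\partial_x^i\partial_y^j\zeta_y(x)|\le o(1)\ell^{-3/4}\phi_*(y,\ell),\qquad|\zeta_y'(x)|\le o(1)\ell^{-7/4}\phi(x).
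\]
Moreover, $|\cE(Q_y)|\le o(1)\phi(y)$ and $\partial_y\cE(Q_y)=-(\zeta_y,Q_y')$.
\end{lemma}

\begin{proof}
Write $[D^\alpha,\Phi]Q_y$ by \eqref{ker0}. The region $|z|\le1$ contributes $O(\ell^{-2}\phi(x))$. For $|z|>1$, \eqref{W} gives $|\Phi(x)-\Phi(x+z)|\lesssim(\ell+|z|)^{9/8}\phi_*(y,\ell)$. We use $Q(x+z-y)\lesssim\ell^{-2}$ if $|z|\le\ell/2$, and $Q\in L^1$ otherwise. The result is $O(\ell^{-7/8}\phi_*(y,\ell))$. The same bound holds for $(\Phi-\Phi(y))Q_y$, and for the derivatives of both terms since $|\phi^{(n)}|\lesssim\phi$. This gives the first estimate for large $\ell$. For bounded $\ell$, dominated convergence shows that $\partial_x^i\partial_y^j\zeta_y/\phi(y)$ tends to its flat value at $\alpha=1$, which is zero.

Next,
\[
\zeta_y'=\phi\,(\zeta_y^\flat)'+\cR_\Phi Q_y-\nu\big(\bar\phi(\cdot,y)-\phi\big)(x-y)Q_y' .
\]
By \eqref{W} and \eqref{ker1}, the last two terms are $O(R^{-1/8}\ell^{-15/8}\phi)$. This gives the second estimate.

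The function $e_1(Q)$ is even, is $O(\jp x^{-4})$, and has integral zero. So
\[
\cE(Q_y)=\int\big(\bar\phi(y,x)-\phi(y)\big)(x-y)e_1(Q_y)\,dx=O(R^{-1/8}\phi(y)).
\]
Finally, the gradient of $\cE$ at $Q_y$ is $\zeta_y-\nu\Phi(y)Q_y$, which gives the last formula.
\end{proof}

The functions $\zeta_y$ decay too slowly to be summed with a small bound, so we cut each one before the nearest soliton. Let $0\le\vartheta\le1$ be smooth, supported in $[-\frac13,\frac13]$ and equal to $1$ on $[-\frac14,\frac14]$. Put $\vartheta_{y,d}=\vartheta((\cdot-y)/d)$, with $\vartheta_{y,\infty}=1$, and
\begin{gather*}
\gamma(y,d)=\cE(Q_y)+(u-Q_y,\vartheta_{y,d}\zeta_y),\\
\Gamma(u,X)=\sum_j\gamma(x_j,d_j),\qquad Z_X=\sum_j\vartheta_{x_j,d_j}\zeta_{x_j}.
\end{gather*}
The point of the next lemma is that $\Gamma$ depends very little on the choice of $X$.

\begin{lemma}\label{L:jump}
Let $L$ be large, let $X,Y$ be $L$-separated, and let $u\in L^2(\phi\,dx)$. With $\cD_0=\cD_0(u,X)+\cD_0(u,Y)$, one has $\|S_X-S_Y\|_{\alpha,\phi}^2\lesssim\cD_0$ and
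\[
|\Gamma(u,X)-\Gamma(u,Y)|+\Big\|Z_X'-\sum_{y\in Y}\zeta_y'\Big\|_{1/\phi}^2\le o(1)\cD_0 .
\]
\end{lemma}

\begin{proof}
For $x\in X$ let $\rho_x=\min(1,\dist(x,Y))$, and define $\rho_y$ for $y\in Y$ symmetrically. Put $\rho^2=\sum_{x\in X\cup Y}\phi(x)\rho_x^2$.

\emph{The mismatch.} Divide $X\cup Y$ into pairs $\{x,y\}$ with $|x-y|<L/3$ and single points. Different groups are at distance at least $L/3$. Accordingly, $S_X-S_Y$ is a sum of terms $Q_x-Q_y$, $Q_x$ or $-Q_y$. Each term, and its image under $D^\alpha$, is bounded by $C\sum\rho_x\jp{\cdot-x}^{-2}$, where the sum runs over its group. Schur's test gives $\|S_X-S_Y\|_{\alpha,\phi}\lesssim\rho$. On the other hand, for $x$ in a group, the term of that group has norm $\gtrsim\rho_x$ in $L^2(x-2,x+2)$. Hence
\[
\rho_x\lesssim\|S_X-S_Y\|_{L^2(x-2,x+2)}+L^{-1/4}\sum_{x'\in X\cup Y}\rho_{x'}k(x-x').
\]
For large $L$, Schur's test yields $\rho^2\lesssim\|S_X-S_Y\|_\phi^2\lesssim\cD_0$. This proves the first assertion.

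For $x_j\in X$, let $n_{x_j}$ be the norm of $u-Q_j$ in $L^2(|x-x_j|<d_j/2;\phi\,dx)$. Define $n_y$ for $y\in Y$ in the same way. The intervals belonging to one set are disjoint, so the last bound of Lemma \ref{L:sum} gives $\sum n_x^2+\sum n_y^2\lesssim\cD_0$.

\emph{Comparison of $\Gamma$.} Since $\phi_*(y,\ell)\le\min(\phi(x),\phi(y))$, Lemma \ref{L:zeta} gives
\begin{equation}\label{zL2}
\|\partial_x^i\partial_y^j(\vartheta_{y,d}\zeta_y)\|_{1/\phi}\le o(1)\phi(y)^{1/2}.
\end{equation}
A point $x$ with $\rho_x=1$ therefore contributes at most $o(1)(\phi(x)+n_x^2)$ to $\Gamma$.

The other points form pairs $x\in X$, $y\in Y$ with $|x-y|=\rho_x<1$. Let $d$ and $d'$ be their distances to the nearest neighbors in $X$ and $Y$. By symmetry we may assume $d\le d'$. We first move the center from $x$ to $y$, using
\[
\partial_s\gamma(s,d)=-\big(Q_s',(1-\vartheta_{s,d})\zeta_s\big)+\big(u-Q_s,\partial_s(\vartheta_{s,d}\zeta_s)\big).
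\]
By Lemma \ref{L:zeta} and \eqref{zL2},
\[
|\gamma(y,d)-\gamma(x,d)|\le o(1)\big(\phi_*(x,d)d^{-11/4}+\phi(x)\rho_x^2+n_x^2\big).
\]
The sum of the first terms over all pairs is $o(1)(V(X)+V(Y))$.

Next we change $d$ to $d'$, assuming $d<\infty$. Let $x^*\in X$ be at distance $d$ from $x$. If $\rho_{x^*}<1$, then $d'\le d+\rho_x+\rho_{x^*}$. So in all cases $\vartheta_{y,d'}-\vartheta_{y,d}$ and its derivative are $O(\rho_x+\rho_{x^*})$. They are supported in $d/4\le|\cdot-y|\le d'/3$, where $\phi_*(y,\ell)\lesssim\min(\phi(x),\phi(x^*))$. Thus, for $i=0,1$,
\begin{equation}\label{dd}
\big\|\partial_x^i\big((\vartheta_{y,d'}-\vartheta_{y,d})\zeta_y\big)\big\|_{1/\phi}^2\le o(1)\big(\phi(x)\rho_x^2+\phi(x^*)\rho_{x^*}^2\big).
\end{equation}
It follows that $|\gamma(y,d')-\gamma(y,d)|\le o(1)(\phi(x)\rho_x^2+\phi(x^*)\rho_{x^*}^2+n_y^2)$. Each $x^*$ occurs at most twice. Summing, we get the bound for $\Gamma$.

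\emph{Comparison of $Z$.} We decompose $Z_X-Z_Y$ in the same way. The supports of the pieces have bounded overlap, so \eqref{zL2} and \eqref{dd} give $\|Z_X'-Z_Y'\|_{1/\phi}^2\le o(1)\rho^2$. Finally, by Lemma \ref{L:zeta},
\[
\big|\big((1-\vartheta_{y,d})\zeta_y\big)'\big|\le o(1)\,\phi\,k(\cdot-y)\mathbf 1_{|\cdot-y|\ge d/4}.
\]
So $\|Z_Y'-\sum_{y\in Y}\zeta_y'\|_{1/\phi}^2\le o(1)V(Y)$ by Lemma \ref{L:sum}.
\end{proof}

\subsection{End of the proof}
Fix $L$ so that Lemmas \ref{L:coer} and \ref{L:jump} hold, and let $a$ be the constant of Lemma \ref{L:coer}. For a small $\tau\in(0,1)$ define
\[
\mathcal G(u)=\inf_X\big\{\tau\cD_0(u,X)-\Gamma(u,X)\big\},
\]
where $X$ runs over the $L$-separated sets. We take $\alpha$ and $R$ so that the factor $o(1)$ in Lemma \ref{L:jump} is at most $\tau/2$. Comparison with the empty set then gives $-\frac\tau2\|u\|_\phi^2\le\mathcal G(u)\le\tau\|u\|_\phi^2$. Since $\phi\in L^1$, the norms $\|S_X\|_\phi$ and $\|Z_X\|_{1/\phi}$ are bounded independently of $X$. So the functions under the infimum are uniformly Lipschitz on bounded sets, and so is $\mathcal G$.

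By continuity, it suffices to prove \eqref{right} for an $H^\infty$ solution. In the moving frame, let
\[
\cL_X(t)=\cE(u)-\Gamma(u,X)+\tau\cD_0(u,X),
\]
so that $\cL=\inf_X\cL_X$. These functions are Lipschitz on $[t_1,t_2]$, uniformly in $X$.

Suppose that $\cL_X(t)\le\cL(u(t))+\delta$ at some time $t$, and let $Y$ be the set given by Lemma \ref{L:coer} for $u(t)$. Lemma \ref{L:jump} gives $\cD_0(u,X)\le3\cD_0(u,Y)+2\delta/\tau$, and then $\cD(u,X)\lesssim\cD(u,Y)+\delta/\tau$. We have
\[
-\cL_X'(t)=\cJ(u,Y)-\Big(r,Z_X'-\sum_{y\in Y}\zeta_y'\Big)+2\tau\big(r,(\phi(u-S_X))'\big).
\]
Recall that $\|r\|_\phi^2\lesssim\cD(u,Y)$. By Lemmas \ref{L:coer}, \ref{L:jump} and \ref{L:com}(b),
\[
-\cL_X'(t)\ge(a-C\tau-o(1))\cD(u,Y)-C_\tau\delta\ge\frac a2\,\mathfrak d(u(t))-C_\tau\delta,
\]
provided that we choose $\tau$ small, and then $\alpha$ close to $1$ and $R$ large.

Divide $[t_1,t_2]$ into intervals of length $\eta$. On each of them choose $X$ so that $\cL_X\le\cL+\eta^2$ at the left endpoint. The last inequality then holds throughout the interval with $\delta=O(\eta)$. Integrating, summing and letting $\eta\to0$, we obtain \eqref{right} with the constant $a/2$. This proves Theorem \ref{T:right}. \qed

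\medskip
The number $\alpha_0$ is fixed by the restrictions made here and in Lemma \ref{L:pos}. None of them involves the solution.

\appendix
\section{Proofs of the auxiliary lemmas}\label{S:app}

We use two kernel formulas. Rotating the contour of integration shows that the kernel of $(1+D^\alpha)^{-1}$ is
\[
G(x)=\frac{\sin(\pi\alpha/2)}\pi\int_0^\infty\frac{s^\alpha e^{-s|x|}\,ds}{1+2s^\alpha\cos(\pi\alpha/2)+s^{2\alpha}} .
\]
So $G$ is positive and decreasing in $|x|$, $\int G=1$, and, uniformly in $\alpha$,
\begin{equation}\label{G}
(-1)^nG^{(n)}(x)\sim_nx^{-1-\alpha-n}\qquad(x\ge1).
\end{equation}
Next, the singular integral representation of $D^\alpha$ gives, with $c_\alpha\sim1$,
\begin{equation}\label{ker0}
[D^\alpha,\Omega]f(x)=c_\alpha\,\mathrm{p.v.}\!\int\frac{\Omega(x)-\Omega(x+z)}{|z|^{1+\alpha}}f(x+z)\,dz .
\end{equation}
Let $\bar\omega(x,y)=(\Omega(x)-\Omega(y))/(x-y)$. Differentiate \eqref{ker0}, subtract $\omega(x)\partial_x[D^\alpha,x]f=\alpha\omega D^\alpha f$, and integrate by parts in $z$. The result is
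\begin{equation}\label{ker1}
\cR_\Omega f(x)=-(1+\alpha)c_\alpha\,\mathrm{p.v.}\!\int\frac{\bar\omega(x,x+z)-\omega(x)}{|z|^{1+\alpha}}f(x+z)\,dz .
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:com}]
(a) The kernel of $[D^{\alpha/2},\Omega]$ is bounded by a multiple of $\min(\|\Omega\|_\infty,|z|\|\omega\|_\infty)|z|^{-1-\alpha/2}$. The other two estimates follow from Young's inequality on the Fourier side, because $\epsilon\le\frac12$ and
\[
\frac{\big||\xi|^\alpha-|\eta|^\alpha\big|}{|\xi-\eta|}\lesssim(|\xi|+|\eta|)^\epsilon,\qquad
\Big|\xi\,\frac{|\xi|^\alpha-|\eta|^\alpha}{\xi-\eta}-\alpha|\eta|^\alpha\Big|\lesssim|\xi-\eta|(|\xi|+|\eta|)^\epsilon .
\]

(b), (c) Let $\omega$ be either weight, so that $\omega(x)\lesssim\jp{x-y}^2\omega(y)$. We have $f'=G'*(f+D^\alpha f)$. This convolution is bounded on $L^2$, and its kernel is $O(|x|^{-3})$ for $|x|\ge1$. Splitting into unit intervals shows that it is bounded on $L^2(\omega\,dx)$. Hence $\|f'\|_\omega\lesssim\|f\|_{\alpha,\omega}$.

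By Taylor's formula, the part $|z|\le1$ of \eqref{ker1} is bounded by
\[
CR^{-1}\omega(x)\int_{|z|\le1}\big(|z|^{-\alpha}|\nabla_zf(x)|+|z|^{1-\alpha}|f(x+z)|\big)\,dz .
\]
Its norm in $L^2(dx/\omega)$ is $\lesssim R^{-1}\|f\|_{\alpha,\omega}$. In case (b), \eqref{W} bounds the part $|z|>1$ by $CR^{-1/8}\phi\,(k*|f|)$, and Schur's test applies. In case (c), $\bar\omega(x,\cdot)\lesssim\jp{x/R}^{-1}$. Therefore
\[
|\bar\omega(x,x+z)-\omega(x)|\lesssim\omega(x)^{1/2}\min(1,|z|/R),
\]
and we use $\int_{|z|>1}\min(1,|z|/R)|z|^{-1-\alpha}dz\le C_\alpha/R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Q}]
The Pohozaev identities \cite{FL} give
\[
\|D^{\alpha/2}Q\|_2^2=\frac1{3\alpha}\int Q^3,\qquad\|Q\|_2^2=\frac{3\alpha-1}{3\alpha}\int Q^3 .
\]
These imply \eqref{poh}. They also show that the quotient minimized by $Q$ in the Gagliardo--Nirenberg inequality is comparable to $\|Q\|_2$. Comparison with a fixed test function bounds $Q$ in $H^{1/2}$. The equation $Q=G*Q^2$ then bounds $Q$ in every $H^n$, and it gives $Q(0)\ge1$.

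By monotonicity $Q(x)\lesssim|x|^{-1/2}$, and by \eqref{G} we have $Q(x)\le Q(x/2)^2+Cx^{-2}$. Two iterations give $Q\lesssim\jp x^{-2}$. Splitting $G$ by a smooth cutoff at scale $|x|$, we get
\[
|Q^{(n)}(x)|\lesssim\sup_{|y|\ge|x|/2}|(Q^2)^{(n)}(y)|+|x|^{-2-n}\qquad(|x|\ge4).
\]
Iteration and induction on $n$ give the stated decay. As $\alpha\to1$, every limit point of $Q$ is an even, positive, decaying solution of $DQ+Q=Q^2$. It equals $U$ by \cite{AT}.

Finally, $W=G*F$ with $F=Q^2*Q^2$. The function $F$ is even and nonincreasing in $|x|$. It decays uniformly in $\alpha$, and $F\gtrsim1$ on a fixed neighborhood of $0$. For $x>0$,
\[
-W'(x)=\int_0^\infty|G'(y)|\big(F(x-y)-F(x+y)\big)\,dy,
\]
and the integrand is nonnegative. Keeping only $y$ near $x$ and using \eqref{G}, we get $-W'(x)\gtrsim x^{-2-\alpha}\ge x^{-13/4}$ for large $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:sq}]
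Let $\varphi$ be a Schwartz function and $F_N=N\varphi(N\cdot)*F$. For $|y|\le1/N$ we have $|F_N(x+y)|+N^{-1}|F_N'(x+y)|\lesssim\cM F(x)$. For $Y\ge1/N$, split $F$ at distance $2Y$ from $x$ and apply Young's inequality to the near part. This gives
\[
\int_{|y|\le Y}|F_N(x+y)|^2\,dy\lesssim N^{1/3}Y^{4/3}\cM F(x)^2 .
\]
Summing over dyadic $Y$ yields $\cS F_N\lesssim N^{\alpha/2}\cM F$. So the Littlewood--Paley pieces of $f$ satisfy
\[
\cS(P_Nf)\lesssim\min\big(N^{\alpha/2}\cM f,\ N^{-\alpha/2}\cM(D^\alpha f)\big).
\]
It remains to sum over dyadic $N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:sum}]
The first inequality is Peetre's. The bound $\phi*k(y)\lesssim\phi(y)$ is clear for $|y|\le R$, and for the contribution of $|x|\ge|y|/2$. The remaining contribution is $\lesssim R|y|^{-7/4}\lesssim\phi(y)$.

If $\ell\le\max(R,|y|/2)$, then $\phi\sim\phi_*(y,\ell)$ on $[y-\ell,y+\ell]$. Otherwise $\phi_*(y,\ell)\sim(R/\ell)^{9/8}$, and we use $\int\phi\lesssim R$. This proves the first bound in \eqref{W}. The second follows from it when $|x-y|\ge R$, and from $|\phi'|\lesssim\phi/R$ otherwise.

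Let $b_j=\sum_{i\ne j}k_i(x_j)$, $\ g_l=x_{l+1}-x_l$ and $\phi_l=\min(\phi(x_l),\phi(x_{l+1}))$. By the Cauchy--Schwarz and Peetre inequalities,
\[
\sum_j\phi(x_j)b_j^2\lesssim\sum_{i<j}(j-i)^{9/8}\,\frac{\min(\phi(x_i),\phi(x_j))}{(x_j-x_i)^{19/8}} .
\]
Put $n=j-i$. The minimum is at most $\phi_l$ for $i\le l<j$, and by Jensen's inequality
\[
(x_j-x_i)^{-19/8}\le n^{-19/8}\,\frac1n\sum_{i\le l<j}g_l^{-19/8}.
\]
For given $l$ and $n$ there are at most $n$ pairs $(i,j)$. So the sum is $\lesssim\sum_nn^{-5/4}\sum_l\phi_lg_l^{-19/8}\lesssim V(X)$.

Since $\sum k_j\lesssim1$, we have $({\sum}'k_ik_j)^2\lesssim{\sum}'k_i^2k_j^2+{\sum}'k_ik_jk_l$. In each term, consider the region where $x_j$ is the center nearest to $x$. There $k_i(x)\lesssim k_i(x_j)$ and $k_l(x)\lesssim k_l(x_j)$. As $\int\phi k_j\lesssim\phi(x_j)$, the second and third quantities are $\lesssim\sum\phi(x_j)b_j^2$.

For the last quantity we argue by duality. Let $F\in L^2$ and $F^*=(\mathsf M|F|^{16/9})^{9/16}$, so that $\|F^*\|_2\lesssim\|F\|_2$. Let $J_j=\{|x-x_j|<d_j/4\}$. For $\ell\ge d_j/4$, both the supremum and the integral of $\phi$ over $[x_j-\ell,x_j+\ell]$ are $\lesssim\ell^{9/8}\phi_*(x_j,d_j)$. H\"older's inequality gives
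\[
\int_{|x-x_j|\le\ell}|F|\phi^{1/2}\lesssim\ell^{9/8}\phi_*(x_j,d_j)^{1/2}\inf_{J_j}F^* .
\]
Multiplying by $\ell^{-7/4}$ and summing over dyadic $\ell\ge d_j/4$, we obtain
\[
\int_{|x-x_j|\ge d_j/4}|F|\phi^{1/2}k_j\lesssim d_j^{-9/8}\phi_*(x_j,d_j)^{1/2}\|F^*\|_{L^2(J_j)} .
\]
The intervals $J_j$ are disjoint, and $\sum_j\phi_*(x_j,d_j)d_j^{-9/4}\le2V(X)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\end{document}
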